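\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\wH}{\widetilde H}
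\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\N}{\mathrm N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Central $L$-values of Hilbert modular forms with nebentypus]{On the non-vanishing of central $L$-values of Hilbert modular forms with non-trivial nebentypus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\ne\QQ$ be a totally real field. We consider the Hilbert newforms over $F$ of even weight with a fixed level and a fixed non-trivial nebentypus. We prove that the proportion of these forms whose central $L$-value is non-zero tends to one as the weight grows. If only one component of the weight grows, the number of exceptions is bounded. The proof uses completed homology at infinitely many primes and a second moment estimate for quadratic twists.
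\end{abstract}

\subjclass[2020]{11F67, 11F41, 11F85, 11R23}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d\ge2$. Fix a Hecke character $\omega$ of $F$ of finite order that is trivial at the infinite places, and an ideal $\fn$ divisible by its conductor. A weight is a tuple $k=(k_\sigma)$ of positive even integers indexed by the real places of $F$. We write $\cF_k=\cF_k(\fn,\omega)$ for the set of cuspidal automorphic representations $\pi$ of $\GL_2(\Ad_F)$ with central character $\omega$ and conductor dividing $\fn$ such that each $\pi_\sigma$ is the discrete series of weight $k_\sigma$. By Shimizu's dimension formula \cite{Shz}, the size of $\cF_k$ has the order of $\prod_\sigma k_\sigma$. We normalize $L(s,\pi)$ so that its centre is $s=1/2$.

Suppose that $\omega\ne1$. The functional equation then forces no central zero, and one expects that
\begin{equation}\label{NV}\tag{NV}
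\lim_{\prod k_\sigma\to\infty}\frac{\#\{\pi\in\cF_k:L(1/2,\pi)\ne0\}}{\#\cF_k}\stackrel{?}{=}1.
\end{equation}
This would follow from the density conjecture of Katz and Sarnak \cite{KS} on low-lying zeros. When $\omega=1$, the same is expected among the forms with root number $+1$.

Most earlier work concerns the case $\omega=1$. Over $\QQ$, and on average over the weight, Iwaniec and Sarnak \cite{IS} obtained the proportion $1/2$. Under the generalized Riemann hypothesis this rises to $9/16$ by \cite{ILS}. For individual weights, Luo \cite{Luo} obtained a positive proportion, which was made explicit by Balkanova and Frolenkov \cite{BF}. For quadratic twists of elliptic modular forms of level one, Xue \cite{Xue} has recently reached the proportion one, using congruences modulo $2$. Over a totally real field, Trotabas \cite{Tr} proved that a positive proportion of central values are non-zero in the level aspect. Wei, Yang and Zhao \cite{WYZ} did so uniformly in the weight and level aspects. These results leave the following question open.

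\begin{question}\label{Q}
Does \eqref{NV} hold, and how many exceptions can there be in a given weight?
\end{question}

Let $\Sigma$ be a non-empty set of real places and fix $k_\sigma$ for $\sigma\notin\Sigma$. We put
\[
|k|=\prod_{\sigma\in\Sigma}k_\sigma,\qquad \Delta(k)=|k|\big/\min_{\sigma\in\Sigma}k_\sigma.
\]

\begin{theorem}\label{thm:main}
Suppose that $\omega\ne1$. Then
\[
\#\{\pi\in\cF_k(\fn,\omega):L(1/2,\pi)=0\}=O(\Delta(k)),
\]
where the implied constant depends only on $F$, $\fn$, $\omega$, $\Sigma$ and the fixed components of the weight. In particular, \eqref{NV} holds.
\end{theorem}

The last assertion follows from the first, since every sequence of weights has a subsequence along which each $k_\sigma$ is constant or tends to infinity. In parallel weight $k$, there are $O(k^{d-1})$ exceptions in a family whose size has the order of $k^d$. When $\Sigma$ has one element, there are $O(1)$ exceptions. Applying the theorem to $\pi\otimes\psi$ gives a statement about twists.

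\begin{corollary}\label{cor:twist}
Let $\psi$ be a Hecke character of finite order with $\omega\psi^2\ne1$, where $\omega$ may now be trivial. Then $L(1/2,\pi\otimes\psi)\neq0$ for all but $O(\Delta(k))$ of the $\pi\in\cF_k(\fn,\omega)$.
\end{corollary}

The proof has three parts. We first show that, for suitable primes $p$, the vanishing of the central value is a constructible condition on the spectrum of a $p$-adic Hecke algebra, away from a negligible locus. If the theorem fails, the central value therefore vanishes on the whole of one of finitely many pieces of the family. By varying $p$, we then propagate this vanishing to many quadratic twists. Finally, a second moment estimate shows that so many twists cannot vanish together.

Several ideas are taken from earlier work. Over $\QQ$, the modular symbol $\{0,\infty\}$ was studied as a functional on completed cohomology by Emerton, Pollack and Weston \cite{EPW} and by Colmez and Wang \cite{CW}. Our use of the eigenspaces of the Weyl element is an automorphic form of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}. It is available for forms that are not self-dual because we choose $p$ so that $\omega$ is trivial above $p$. Counting forms by means of completed homology goes back to Calegari--Emerton \cite{CE} and Marshall \cite{Ma}, and we use the sharp estimate of Fu \cite{Fu}. Changing the prime in order to alter local types is familiar from the work of Khare and Wintenberger \cite{KW}.

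\subsection*{Outline of the article}
Section~\ref{S:prelim} collects what we need about Iwasawa modules, the $p$-adic local Langlands correspondence and completed homology. The three parts of the proof occupy Section~\ref{S:proof}. Two examples are given in Section~\ref{S:ex}.

\section{Notation and preliminary results}\label{S:prelim}

We may enlarge $\fn$, so we assume that it is divisible by $2$ and by the different of $F$. We may also assume that $\min_{\sigma\in\Sigma}k_\sigma$ is large. Implied constants never depend on the varying components of $k$. Put $r=\#\Sigma$.

Call a rational prime $p$ \emph{good} if it is prime to $\fn$ and splits completely in the Galois closure over $\QQ$ of the narrow ray class field of $F$ modulo $8\fn$. Every prime $\fl$ of $F$ above such a $p$ has a totally positive generator $\alpha\equiv1\bmod 8\fn$. Hence $p\equiv1\bmod8$ and the local character $\omega_\fl$ is trivial. The quadratic character $\chi_\fl$ of $F(\sqrt\alpha)/F$ has conductor $\fl$ and is trivial at all places dividing $\fn\infty$.

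In this section we fix a good prime $p$ and an isomorphism $\overline{\QQ}_p\cong\CC$. The latter identifies $\Sigma$ with a set $P$ of places above $p$. Set
\[
G=\prod_{v\in P}G_v,\quad G_v=\PGL_2(\Qp),\quad K=\prod_{v\in P}\PGL_2(\Zp),\quad V_k=\bigotimes_{v\in P}V_{k_v},
\]
where $V_{k_v}=\mathrm{Sym}^{k_v-2}\otimes\det^{1-k_v/2}$. Let $K_1\subset K$ be the first congruence subgroup. Let $A=\prod A_v$ be the diagonal torus of $G$ and $A_0=A\cap K$. Then $A/A_0\cong\ZZ^r$ is generated by the elements $t_v=\diag(p,1)$. Our coefficients lie in a sufficiently large finite extension $E$ of $\Qp$, with ring of integers $\cO$ and uniformizer $\varpi$.

\subsection{Generalities on $\Lambda$-modules}
Let $\Lambda=\cO[[K]]$. For a finitely generated $\Lambda$-module $M$, let $\rk(M)$ be its rank over $\cO[[K_1]]$ divided by $[K:K_1]$.

\begin{lemma}\label{lem:Fu}
For every representation $\tau$ of $K/K_1$, we have
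\begin{align*}
\dim H_0(K,M\otimes V_k\otimes\tau)&=\rk(M)\dim(\tau)|k|+O(\Delta(k)),\\
\dim H_i(K,M\otimes V_k\otimes\tau)&=O(\Delta(k))\qquad(i>0).
\end{align*}
\end{lemma}
\begin{proof}
With $K_1$ in place of $K$ and the $\cO[[K_1]]$-rank in place of $\rk$, this is \cite[Theorem~1.4]{Fu}. That gives the second estimate, and the first one when $\rk(M)=0$.

The group $K$ has no non-trivial finite normal subgroup, so $\Lambda/\varpi$ is a prime ring by \cite[Theorem~A]{AB}. Hence $\Lambda$ is prime and its ring of quotients is simple Artinian. Put $e=[K:K_1]$. The modules $M^{e}$ and $\Lambda^{e\,\rk(M)}$ have the same rank, so they become isomorphic over that ring. There are thus maps between them in both directions with cokernels of rank zero. These give the upper and lower bounds in the first estimate.
\end{proof}

\subsection{Representations of $G$}\label{S:local}
We recall the results of Pa\v sk\=unas \cite[\S1.1]{Pas}, in the form for products given in \cite[Appendix~B]{GN} and \cite[\S3.4]{Pan}. For each $v$, fix a finite set of blocks of absolutely irreducible smooth mod $p$ representations of $G_v$. Let $\mathfrak C$ be the category of Pontryagin duals of the locally finite smooth $\cO$-torsion representations of $G$ whose constituents lie in these blocks. After enlarging $E$, the dual of any admissible representation belongs to such a category.

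The category $\mathfrak C$ has an $\cO$-flat projective generator $\cP=\widehat\bigotimes\cP_v$. It is linear over $Z=\widehat\bigotimes Z_v$, where $Z_v$ is a finite product of universal deformation rings of two-dimensional pseudocharacters of $G_{\Qp}$ with cyclotomic determinant. The ring $\End(\cP)$ is finite over $Z$. We say that $M\in\mathfrak C$ is of \emph{finite type} if $\Hom(\cP,M)$ is finitely generated over $Z$. Duals of admissible representations are of finite type.

Let $\TT$ be a commutative finite $Z$-algebra acting on such an $M$. A \emph{point} of $\TT$ is a continuous homomorphism $x$ to a sufficiently large finite extension $E'$ of $E$. We write $M_x=M\otimes_{\TT,x}E'$. We call $x$ \emph{irreducible} if for every $v$ its restriction to $Z_v$ is the trace of an absolutely irreducible representation $\rho_v$. This is an open condition on $\Spec\,\TT[1/p]$. We shall use two facts.
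\begin{enumerate}[(P1)]
\item If $x$ is irreducible, then $\End(\cP)\otimes_{Z,x}E'$ is a matrix algebra. Consequently $M_x$ is a finite direct sum of copies of $\Pi_x^*=\widehat\bigotimes_v\Pi(\rho_v)^*$, where $\Pi(\rho_v)$ is Colmez's Banach space representation.
\item If $x$ is not irreducible and $\tau$ is a product of cuspidal representations of $\PGL_2(\mathbb F_p)$, then $\Hom_K(M_x,V_k\otimes\tau)=0$.
\end{enumerate}
For (P2), take $v$ at which $x$ is reducible. The $G_v$-maps to the dual of $\cP_v\otimes_{Z_v,x}E'$ separate the points of the dual of $M_x$. Their target has finite length and its constituents are subquotients of continuous principal series. These have no supercuspidal locally algebraic vectors.

\begin{lemma}\label{lem:derived}
The category $D^b(\mathfrak C)$ is equivalent to the full subcategory of the bounded derived category of duals of smooth $\cO$-torsion representations of $G$ formed by the complexes with homology in $\mathfrak C$. In particular, this subcategory is $Z$-linear.
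\end{lemma}
\begin{proof}
It suffices to show that $\mathrm{Ext}$ groups between locally finite representations are the same in the locally finite and the smooth categories. The injective objects of the former are the summands of direct sums of copies of $\cP^\vee$. Locally finite representations are transfinite extensions of irreducible ones. So it suffices to show that the higher smooth $\mathrm{Ext}$ groups from an irreducible $\bigotimes\beta_v$ to such a direct sum vanish.

As $\cP^\vee$ is divisible, we may work over $\cO/\varpi$ and replace it by $\bigotimes\cP_v^\vee[\varpi]$. Each $\beta_v$ has a two-term resolution by compact inductions of finite-dimensional representations of compact open subgroups \cite[Chapter~III]{Col}. Hence the $\mathrm{Ext}$ groups in question commute with direct sums and satisfy the K\"unneth formula. They vanish because $\cP_v^\vee$ is injective among all smooth representations of $G_v$ by \cite[Corollary~5.18]{Pas}.
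\end{proof}

The homology $H_i(A,M)$ is the Pontryagin dual of the smooth cohomology $H^i(A,M^\vee)$. After taking coinvariants under the torsion subgroup of $A$, it is computed by a Koszul complex in $2r$ variables. For the dual of a Banach space representation, we compute with a lattice and invert $p$. There is an edge map $H_r(A,M)\to(M_{A_0})^{A/A_0}$.

\begin{lemma}\label{lem:Colmez}
Let $\rho$ be an absolutely irreducible two-dimensional representation of $G_{\Qp}$ with cyclotomic determinant, and put $\Pi=\Pi(\rho)$.
\begin{enumerate}[(a)]
\item We have $H_0(A_v,\Pi^*)=0$ and $\dim H_1(A_v,\Pi^*)=2$.
\item Suppose that $\Pi$ contains $V_{k_v}\otimes\pi_v$, where $\pi_v$ is an irreducible smooth principal series. Then this is the space of all locally algebraic vectors of $\Pi$, and the map
\[
H_1(A_v,\Pi^*)\longrightarrow\Hom_{A_v}(V_{k_v}\otimes\pi_v,E')
\]
given by the edge map and restriction is non-zero.
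\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be the $(\varphi,\Gamma)$-module of a lattice in $\rho\cong\rho^*(1)$. By \cite{Col}, we have $\Pi^*\cong(\varprojlim_\psi D^\sharp)[1/p]$, where $t_v$ acts by the shift and $\Zp^\times$ acts through $\Gamma$. The kernel and cokernel of $t_v-1$ are therefore those of $\psi-1$ on $D[1/p]$. These are $H^1_{\mathrm{Iw}}(\Qp,\rho)$ and $H^2_{\mathrm{Iw}}(\Qp,\rho)=0$ (see \cite{CC}). Thus $H_0$ vanishes and
\[
H_1(A_v,\Pi^*)=H^1_{\mathrm{Iw}}(\Qp,\rho)_\Gamma=H^1(\Qp,\rho),
\]
which has dimension two.

For (b), we use the compatibility with the classical local Langlands correspondence (\cite[Chapter~VI]{Col}, \cite[\S7.4]{Em2}). It gives the first assertion, and shows that $\rho$ is de Rham with weights $k_v/2$ and $1-k_v/2$. Moreover $D_{\mathrm{cris}}(\rho)^{\varphi=1}=0$, because the principal series $\pi_v$ is irreducible. So the Bloch--Kato exponential is injective, and $\exp^*$ maps $H^1(\Qp,\rho)$ onto the line $\mathrm{Fil}^0D_{\mathrm{dR}}(\rho)$.

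Let $e$ be a basis of $D_{\mathrm{dR}}(\rho)/\mathrm{Fil}^0$. In Colmez's Kirillov model, the function equal to $e$ on $\Zp^\times$ and to zero elsewhere is a locally algebraic vector $u$ fixed by $\Zp^\times$. For $z\in H^1_{\mathrm{Iw}}(\Qp,\rho)\subset\Pi^*$ with image $z_0\in H^1(\Qp,\rho)$, the value $z(u)$ is a fixed non-zero multiple of $\langle\exp^*z_0,e\rangle$. This is the duality formula for the Kirillov model (\cite[\S VI.5]{Col}, \cite[Proposition~4.12]{Dos}) combined with the explicit reciprocity law \cite[Theorem~II.6]{Be1}; compare \cite[\S7]{EPW}. Hence $z(u)\ne0$ for some $z$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $M$ be of finite type with an action of $\TT$. The $\TT$-modules $H_i(A,M)$ are finitely generated. If $x$ is irreducible, then $H_r(A,M)\otimes_{\TT,x}E'=H_r(A,M_x)$.
\end{lemma}
\begin{proof}
Up to finite-dimensional pieces, the dual of an irreducible mod $p$ representation of $G_v$ is $\varprojlim_\psi D^\sharp$ for a mod $p$ \'etale $(\varphi,\Gamma)$-module $D$ (see \cite{Be2}). Its $A_v$-homology is finite, by the computation in the preceding proof. By the K\"unneth formula, every object of finite length in $\mathfrak C$ has finite $A$-homology.

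The Koszul complex of $M$ on a set of generators of the radical of $Z$ has homology of finite length, so it has finite $A$-hyperhomology. We now remove the generators one at a time. If the cone of one of them, say $z$, on a complex of compact $Z$-modules has finitely generated homology, then the homology of the complex is finitely generated modulo $z$. It is then finitely generated by Nakayama's lemma for compact modules. This proves the first assertion.

Lemma~\ref{lem:Colmez}(a) and the K\"unneth formula give $H_i(A,\Pi_x^*)=0$ for $i<r$. Localize at $x$, and suppose that $H_{i-1}(A,-)$ vanishes on all objects of finite type with an action of $\TT$, as it does for $i=0$. Then $H_i(A,-)$ is right exact, so it commutes with $\otimes_{\TT,x}E'$. If $i<r$, it vanishes by (P1) and Nakayama's lemma. Induction up to $i=r$ gives the second assertion.
\end{proof}

\subsection{Completed homology}
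Let $U$ be the part away from $P$ of the usual group $U_0(\fn)$. For an open subgroup $K'\subset K$, consider the orbifold
\[
Y_{K'}=\PGL_2(F)\backslash\PGL_2(\Ad_F)/\mathrm{PO}(2)^d\,UK'.
\]
Its stabilizers have order prime to $p$, since $p\geq5$ is unramified in $F$. The character $\omega$ and a lattice in $\bigotimes_{\sigma\notin\Sigma}V_{k_\sigma}$ define a local system $\cL$ of $\cO$-modules. As $\omega$ is trivial at $P$, the group $G$ acts on the tower with its local system. Let $C$ be the Pontryagin dual of $\varinjlim_{K'}R\Gamma_c(Y_{K'},\cL\otimes E/\cO)$. Its homology groups $\wH_b$ are finitely generated $\Lambda$-modules \cite{Em1}. From now on, $M=\wH_d$.

Choose $\mathfrak C$ containing every $\wH_b$. By Lemma~\ref{lem:derived}, the endomorphism ring of $C$ in the derived category is a finite $Z$-algebra. Let $\TT$ be its $Z$-subalgebra generated by the Hecke operators at the primes not dividing $\fn p$.

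The group $H_c^b(Y_{K'},\cL\otimes V_k)$ is dual to $H_b(K',C\otimes V_k)$, so $\TT$ acts on it. By \cite{Ha}, it is the sum of an Eisenstein part, of dimension bounded independently of $k$, and a cuspidal part. The latter is zero for $b\neq d$, and for $b=d$ it is
\[
\bigoplus_\pi(\pi^P)^U\otimes\pi_P^{K'}.
\]
Here $\pi$ runs over the cuspidal representations of weight $k$ and central character $\omega$, and $(\pi^P)^U$ denotes the vectors at the finite places outside $P$ on which $U$ acts by the nebentypus. Each $\pi$ occurs once because we divided by the full group $\mathrm{PO}(2)^d$. The algebra $\TT$ commutes with $G$ and with the Hecke operators at $\fn$. By Schur's lemma, it acts on the $\pi$-part through a point $x_\pi$. By strong multiplicity one, $x_\pi$ determines $\pi$ and does not occur in the Eisenstein part.

For an irreducible representation $\tau$ of $K/K_1$, let $\cF_{k,\tau}$ be the set of these $\pi$ for which
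\[
m_\tau(\pi)=\dim\big((\pi^P)^U\otimes(\pi_P\otimes\tau)^K\big)
\]
is non-zero. The numbers $m_\tau(\pi)$ are bounded, and $\cF_{k,1}=\cF_k$. Let $\cU\subset\Spec\,\TT[1/p]$ be the open set obtained from the irreducible locus by removing the supports of the $\wH_b$ with $b\ne d$.

\begin{proposition}\label{pro:count}
There are primes $\fq_1,\dots,\fq_h\in\cU$ with the following property. Let $\cV\subset\Spec\,\TT$ be constructible and let $\tau$ be as above. The number of $\pi\in\cF_{k,\tau}$ with $x_\pi\in\cV$ is $\gg|k|$ if $\cV$ contains some $\fq_i$, and is $O(\Delta(k))$ otherwise.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:Fu} to the hyperhomology spectral sequence of $C$. It shows that the edge map
\begin{equation}\label{eq:edge}
H^b_c(Y_K,\cL\otimes V_k\otimes\tau)\longrightarrow\Hom_K(\wH_b,V_k\otimes\tau)
\end{equation}
has kernel and cokernel of dimension $O(\Delta(k))$. In particular $\rk(\wH_b)=0$ for $b\neq d$. Take $b=d$ and pass to the vectors killed by an ideal $I$ of $\TT$. As $I$ is finitely generated, we obtain
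\[
\sum_{\pi\in\cF_{k,\tau},\ x_\pi(I)=0}m_\tau(\pi)=\rk(M/IM)\dim(\tau)|k|+O(\Delta(k)).
\]
By inclusion and exclusion, the sum over $x_\pi\in\cV$ is $\mu(\cV)\dim(\tau)|k|+O(\Delta(k))$, where $\mu$ is a finitely additive measure on constructible sets that does not depend on $\tau$. Its values lie in $[K:K_1]^{-1}\ZZ_{\ge0}$, so it is a finite sum of positive multiples of $\{0,1\}$-valued measures. On a Noetherian spectrum these are Dirac masses. We let the $\fq_i$ be the primes at which they are supported.

It remains to show that the complement of $\cU$ has measure zero. By \eqref{eq:edge}, all but $O(\Delta(k))$ of the $\pi\in\cF_{k,\tau}$ satisfy $\Hom_K(M_{x_\pi},V_k\otimes\tau)\ne0$. Taking $\tau$ cuspidal, we see from (P2) that the irreducible locus has full measure. Now take $\tau=1$. With $O(\Delta(k))$ exceptions, $x_\pi$ is irreducible and $\Hom_K(\Pi_{x_\pi}^*,V_k)\ne0$. If such an $x_\pi$ lies in the support of $\wH_b$, then (P1) shows that it occurs in $\Hom_K(\wH_b,V_k)$. For $b\ne d$, this space has dimension $O(\Delta(k))$.
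\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{S:proof}

By a \emph{twisting character} we mean a finite, possibly empty, product of characters $\chi_\fl$, where the primes $\fl$ lie above distinct good primes. A \emph{quadratic type} is a character of $K/K_1$ of the form $\prod_v\eta_v\circ\det$ with $\eta_v^2=1$. We write
\[
\epsilon(k)=\big((-1)^{k_\sigma/2-1}\big)_{\sigma\in\Sigma}\in\{\pm1\}^r.
\]

\subsection{Modular symbols}
We keep the good prime $p$ of Section~\ref{S:prelim}.

\begin{proposition}\label{pro:key}
There are sets $\cC_1,\dots,\cC_h$ of automorphic representations with the following properties.
\begin{enumerate}[(a)]
\item For every quadratic type $\eta$, each $\cC_i$ contains $\gg|k|$ elements of $\cF_{k,\eta}$. Their union contains all but $O(\Delta(k))$ elements of $\cF_{k,\eta}$.
\item Fix $i$, a sign $\epsilon\in\{\pm1\}^r$ and a twisting character $\chi$ of conductor prime to $p$, and consider only weights with $\epsilon(k)=\epsilon$. Then one of the following holds:
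\begin{enumerate}[(i)]
\item $L(1/2,\pi\otimes\chi)=0$ for all $k$, all quadratic types $\eta$ and all $\pi\in\cC_i\cap\cF_{k,\eta}$;
\item $L(1/2,\pi\otimes\chi)=0$ for only $O(\Delta(k))$ of the $\pi\in\cC_i\cap\cF_k$.
\end{enumerate}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\fc$ be the conductor of $\chi$. We also write $\chi$ for the unramified character $\chi\circ\det$ of $G$, and we put
\[
N_\chi=H_{d+r}(A,C\otimes\chi).
\]
The lemmas of \S\ref{S:local} apply equally after twisting by $\chi$, so $N_\chi$ is a finitely generated $\TT$-module. It depends only on the components of $\chi$ at $P$, so only finitely many modules $N_\chi$ occur.

Let $n_\fc$ be the adelic upper unipotent matrix whose entry is the inverse of a uniformizer at each prime dividing $\fc$ and is zero elsewhere. Let $U_\fc$ be the group of unit ideles at the finite places outside $P$ that are congruent to $1$ modulo $\fc$. The rule $a\mapsto\diag(a,1)n_\fc$ defines an $A$-equivariant system of proper maps
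\[
F^\times\backslash\Ad_F^\times/\{\pm1\}^dU_\fc(A\cap K')\longrightarrow Y_{K'}.
\]
The sources are oriented and have dimension $d$. The torus-invariant linear form maps the pullback of $\cL$ to the constant sheaf. At level $A_0$, weight the fundamental class of the source by $\chi(a)$. The group $A/A_0\cong\ZZ^r$ preserves the orientation and acts on this class through $\chi$. The mapping torus of this action therefore has a Borel--Moore fundamental class of degree $d+r$, with coefficients twisted by $\chi$. We denote its push-forward by
\[
\delta_\chi\in N_\chi.
\]
The edge map to $H_d(A_0,C\otimes\chi)$ sends $\delta_\chi$ to the usual twisted modular symbol.

Over $\cU$ we have $N_\chi=H_r(A,M\otimes\chi)$. The elements $w_v=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in G_v$ normalize $A$ and give commuting $\TT$-linear involutions of this module. We normalize their signs so that the edge map to $(M\otimes\chi)_{A_0}$ is equivariant. Let $N_\chi^\epsilon$ be the eigenspace of sign $\epsilon$ over $\cU$, and let $\delta_\chi^\epsilon$ be the component of $\delta_\chi$ in it.

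Let $\pi\in\cF_{k,\eta}$ be such that $x=x_\pi$ lies in $\cU$. Each $\pi_v$ with $v\in P$ is a quadratic twist of an irreducible unramified principal series. After localization at $x$, the edge map \eqref{eq:edge} is an isomorphism at every level $K'$. The locally algebraic vectors of weight $k$ in the dual of $M_x$ are thus $V_k\otimes\pi_P\otimes(\pi^P)^U$. By (P1) and Lemma~\ref{lem:Colmez}(b), the multiplicity space of $\Pi_x$ is $(\pi^P)^U$. Lemma~\ref{lem:fibre} now gives
\begin{equation}\label{eq:fibre}
N_\chi\otimes_{\TT,x}E'=\bigotimes_{v\in P}H_1\big(A_v,\Pi(\rho_v)^*\otimes\chi\big)\otimes\big((\pi^P)^U\big)^*.
\end{equation}
By Lemma~\ref{lem:Colmez}, the factor at $v$ has dimension two and maps onto the space $\Hom_{A_v}(V_{k_v}\otimes\pi_v\otimes\chi,E')$. This space is a line, spanned by the product of the torus-invariant form on $V_{k_v}$ and the local Hecke integral at $s=1/2$. The element $w_v$ acts on the former by $(-1)^{k_v/2-1}$. By the local functional equation, it acts on the latter by the root number $\eta_v(-1)$, which is $1$ since $p\equiv1\bmod4$. In particular, $N_\chi^{\epsilon(k)}$ has non-zero fibre at $x$.

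Give the closure of $\fq_i$ in $\cU$ its reduced structure. Choose a dense open subset $\cV_i$ of it that contains no other $\fq_j$ and on which the restrictions of all the $N_\chi^\epsilon$ are free. Put $\cC_i=\{\pi:x_\pi\in\cV_i\}$. Part (a) follows from Proposition~\ref{pro:count}. In particular, $\cC_i$ contains forms with any prescribed value of $\epsilon(k)$, so every $N_\chi^\epsilon$ has positive rank on $\cV_i$.

Now let $\pi\in\cC_i\cap\cF_{k,\eta}$. By what we have just seen, $w_v$ has both eigenvalues on the factor at $v$ in \eqref{eq:fibre}. Restriction to locally algebraic vectors is therefore injective on the $\epsilon(k)$-eigenspace of \eqref{eq:fibre}, and it kills the other eigenspaces. So $\delta_\chi^{\epsilon(k)}$ vanishes at $x_\pi$ if and only if the modular symbol vanishes on all $A_0$-invariant cohomology classes attached to $\pi$.

The values of the modular symbol on these classes are the Hecke integrals
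\[
\int_{F^\times\backslash\Ad_F^\times}\phi(\diag(a,1)n_\fc)\chi(a)\,d^\times a.
\]
For factorizable $\phi$, such an integral is $L(1/2,\pi\otimes\chi)$ times a product of normalized local integrals. At infinity these are non-zero for the cohomological vector (see \cite{RT}). At $\fc$ they are Gauss sums. At $P$ they are non-zero for suitable $A_0$-invariant vectors, and at the remaining places they are non-zero for the new vector. We conclude that
\begin{equation}\label{eq:criterion}
L(1/2,\pi\otimes\chi)=0\quad\Longleftrightarrow\quad\delta_\chi^{\epsilon(k)}\text{ vanishes at }x_\pi.
\end{equation}
If $\delta_\chi^\epsilon$ is zero on $\cV_i$, then \eqref{eq:criterion} gives (i). Otherwise its zero locus in $\cV_i$ is a constructible set containing no $\fq_j$, and Proposition~\ref{pro:count} gives (ii).
\end{proof}

\subsection{Changing the prime}
For the rest of this section, we fix $\epsilon$ and consider only weights with $\epsilon(k)=\epsilon$. We call a twisting character $\chi$ \emph{bad} if the number of $\pi\in\cF_k$ with $L(1/2,\pi\otimes\chi)=0$ is not $O(\Delta(k))$. We have to show that the trivial character is not bad.

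This notion does not involve $p$. On the other hand, for any good $p$ prime to the conductor of $\chi$, Proposition~\ref{pro:key} shows that $\chi$ is bad if and only if (i) holds for some $i$.

\begin{lemma}\label{lem:switch}
Let $\ell$ be a good prime. There is a prime $\fl\mid\ell$ of $F$ such that $\chi\chi_\fl$ is bad whenever $\chi$ is bad and has conductor prime to $\ell$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{pro:key} with $p=\ell$ and choose $\fl\in P$. Let $\eta$ be the quadratic type that is non-trivial exactly at $\fl$. If $\chi$ is bad, then (i) holds for some $i$. Hence $L(1/2,\pi'\otimes\chi)=0$ for $\gg|k|$ elements $\pi'$ of $\cF_{k,\eta}$. For each of them, $\pi=\pi'\otimes\chi_\fl$ lies in $\cF_k$ and $\pi\otimes\chi\chi_\fl=\pi'\otimes\chi$.
\end{proof}

Fix a good prime $p$ once more. By the Chebotarev density theorem, there are good primes $\ell_1<\ell_2<\cdots$, all different from $p$, with $2^j\le\ell_j\ll2^j$. Let $\fl_j\mid\ell_j$ be given by Lemma~\ref{lem:switch}. For a finite set $J$ of positive integers, put $\chi_J=\prod_{j\in J}\chi_{\fl_j}$ and $\fc_J=\prod_{j\in J}\fl_j$.

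\begin{proposition}\label{pro:analytic}
Suppose that $\omega\ne1$. Let $\cC\subset\bigcup_k\cF_k$ satisfy $\#(\cC\cap\cF_k)\gg|k|$. Let $\cJ_n$ be the set of $J\subset\{1,\dots,n\}$ such that $L(1/2,\pi\otimes\chi_J)=0$ for all $\pi\in\cC$. Then $\#\cJ_n=o(2^n)$.
\end{proposition}

This implies Theorem~\ref{thm:main}. Indeed, suppose that the trivial character is bad. By Lemma~\ref{lem:switch}, every $\chi_J$ is bad. By Proposition~\ref{pro:key} at $p$, for every $J$ there is an $i\le h$ such that $L(1/2,\pi\otimes\chi_J)$ vanishes on $\cC_i\cap\bigcup_k\cF_k$. Applying Proposition~\ref{pro:analytic} to these $h$ sets gives $2^n=o(2^n)$, which is absurd.

\subsection{Quadratic twists}
It remains to prove Proposition~\ref{pro:analytic}. Unless stated otherwise, ideals in this subsection are prime to $\fn$.

Choose a completely multiplicative function $\xi$ on ideals with $\xi^2=\omega$. Write the unitarily normalized Hecke eigenvalues of $\pi$ as $\xi(\fm)\lambda(\fm)$. Then $\lambda(\fm)$ is real and
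\begin{equation}\label{eq:Hecke}
\lambda(\fm)\lambda(\fm')=\sum_{\mathfrak d\mid(\fm,\fm')}\lambda(\fm\fm'\mathfrak d^{-2}).
\end{equation}
Let $\PP$ be the product of the spherical Plancherel measures on $\prod_\fp[-2,2]$, and let $\EE$ denote its integral. We regard the $\lambda(\fp)$ as the coordinates on this space and define $\lambda(\fm)$ on it by \eqref{eq:Hecke}. Then $\EE\lambda(\fa)$ is $\N\fa^{-1/2}$ if $\fa$ is a square, and is zero otherwise. For a function $b$ on ideals, set
\[
S[b]=\sum_\fm\frac{\xi(\fm)b(\fm)\lambda(\fm)}{\N\fm^{1/2}}.
\]

Put $T=\exp(n^3)$ and $R=T^r$. Let $\cC(n)$ be the set of $\pi\in\cC$ with $T\le k_\sigma\le2T$ for all $\sigma\in\Sigma$. Let $B$ be a quaternion algebra over $F$ ramified exactly at two real places; this is where we use $F\ne\QQ$. By the Jacquet--Langlands correspondence, we regard the elements of $\cC$ as automorphic representations of $B^\times$.

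\begin{lemma}\label{lem:trace}
There are positive measures $\PP_n$, with integrals $\EE_n$, on the set of automorphic representations of $B^\times$ of level $\fn$ and central character $\omega$, such that:
\begin{enumerate}[(a)]
\item $\PP_n(\cC(n))\gg1$ for large $n$;
\item the joint distribution of the $\lambda(\fp)$ under $\PP_n$ converges weakly to $\PP$;
\item if $b=O(1)$ is supported on $\N\fm\le R^{11/10}$, then
\[
\EE_n|S[b]|^2=\EE|S[b]|^2+O(R^{-1/2}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_\sigma=T$ for $\sigma\in\Sigma$ and $T_\sigma=1$ otherwise. Let $g_\sigma$ be a smooth probability density of size $O(T_\sigma^3)$ on $B_\sigma^\times/F_\sigma^\times$, supported within a distance $c_0/T_\sigma$ of the identity, where $c_0$ is a small constant. Put $f=\bigotimes g_\sigma*g_\sigma^*$. Then $|f|\le f(1)\asymp R^3$. We give a representation $\pi$ the mass $\mathrm{Tr}\,\pi_\infty(f)/f(1)$, multiplied by the dimension of its space of vectors of level $\fn$ and divided by the volume of the compact adelic quotient.

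Let $\pi\in\cC(n)$. Each $\pi_\sigma$ contains $k_\sigma-1$ orthonormal $\mathrm{SO}(2)$-eigenvectors of weight $O(T_\sigma)$. A fixed basis of the Lie algebra sends them to vectors of norm $O(T_\sigma)$. If $c_0$ is small, $\pi_\sigma(g_\sigma)$ therefore moves each of them by at most $1/2$. So $\mathrm{Tr}\,\pi_\infty(f)\gg R$. Since $\#\cC(n)\gg R^2$, we obtain (a).

Integrating the kernel of $f$ and the Hecke operator at $\fa$ over the diagonal gives
\begin{equation}\label{eq:trace}
\EE_n\lambda(\fa)=\EE\lambda(\fa)+O\big(\N\fa^{-1/2}e(\fa)\big).
\end{equation}
Here $e(\fa)$ is the average, over $y$ in a fixed relatively compact fundamental domain, of the number of $\gamma\ne1$ in $B^\times/F^\times$ such that $y^{-1}\gamma y$ lies in the support of the test function. We claim that
\begin{equation}\label{eq:lattice}
\sum_{\N\fa\le X}e(\fa)\ll X^2R^{-3}.
\end{equation}
Indeed, such a $\gamma$ lifts to an element $\beta$ of a fixed $\cO_F$-lattice in $B$ whose reduced norm generates $\fa\fb^2$, with $\fb$ in a fixed set of ideal class representatives. After multiplying by a unit, this norm is $O(X^{1/d})$ at each real place. Write $\beta=\beta_0+\beta_1$, with $\beta_0\in F$ and $\beta_1\ne0$ of trace zero. The support condition gives
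\[
|\beta_0|_\sigma\ll X^{1/2d},\qquad|\beta_1|_\sigma\ll X^{1/2d}/T_\sigma.
\]
There are $O(X^{1/2})$ choices for $\beta_0$. Multiplication by a unit moves the region for $\beta_1$ into a ball of radius $O((X^{1/2}/R)^{1/d})$ in dimension $3d$. This ball contains $O(X^{3/2}R^{-3})$ non-zero lattice points, which proves \eqref{eq:lattice}.

The $\lambda(\fp)$ are bounded in terms of $\fp$, so (b) follows from the convergence of moments in \eqref{eq:trace}. By \eqref{eq:Hecke}, \eqref{eq:trace} and \eqref{eq:lattice}, the error in (c) is at most
\[
R^{o(1)}\sum_{\N\fa\le R^{11/5}}\frac{e(\fa)}{\N\fa}\ll R^{-4/5+o(1)}.\qedhere
\]
\end{proof}

The numbers $\EE(\lambda(\fm)\lambda(\fm'))$ are non-negative. It follows that
\begin{equation}\label{eq:Schur}
\EE|S[b]|^2\le\sum_\fm|b(\fm)|^2\theta(\fm),\qquad\text{where}\quad\theta(\fm)=\sum_{\fm'}\frac{\EE(\lambda(\fm)\lambda(\fm'))}{(\N\fm\,\N\fm')^{1/2}}\ge\frac1{\N\fm}.
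\end{equation}
For a function $c$ on the subsets of $\{1,\dots,n\}$, put $b_c(\fm)=2^{-n}\sum_Jc(J)\chi_J(\fm)$.

\begin{lemma}\label{lem:tail}
There is a constant $a>0$ such that, for $c=O(1)$ and $2\le X\le X'$,
\[
\sum_{X<\N\fm\le X'}|b_c(\fm)|^2\theta(\fm)\ll\exp(-a\sqrt{\log X})+2^{-n}\log X'.
\]
\end{lemma}
\begin{proof}
We have $\theta(\fm)=\prod_\fp\theta_\fp(\mathrm{ord}_\fp\fm)$. With $q=\N\fp$, the relation \eqref{eq:Hecke} gives
\[
\theta_\fp(0)=1+O(q^{-2}),\qquad q\theta_\fp(1)=1+O(q^{-1}),\qquad q^i\theta_\fp(i)=O(i+1).
\]
Let $C_0$ be a large constant. Define a multiplicative function $g$ by $g(\fp)=C_0/q$ if $\fp$ is none of the $\fl_j$, and by $g(\fp^i)=C_0(i+1)$ for all other prime powers. Then
\begin{equation}\label{eq:theta}
\theta(\fm)\ll\frac1{\N\fm}\sum_{\fu\fm'=\fm}g(\fu),\qquad\sum_\fu g(\fu)\N\fu^{-3/4}<\infty,
\end{equation}
where $\fm'$ is restricted to be prime to all the $\fl_j$.

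We count such $\fm'$ of norm at most $y$ with prescribed values $s_i=\chi_{\fl_i}(\fm')$ for $i\le n$. For any $j\le n$, their number is at most the sum of $\prod_{i\le j}(1+s_i\chi_{\fl_i}(\fm'))/2$ over all ideals of $\cO_F$ of norm at most $y$. The non-trivial characters in this product have conductor $\exp(O(j^2))$. By Landau's bound \cite{La}, the sum of such a character is at most a power of its conductor times $y^{1-a_0}$, for some $a_0>0$. The number in question is thus $O(2^{-j}y)$ once $\log y$ exceeds a suitable multiple of $j^2$. Choosing $j$ as large as possible, we get the bound
\[
O\big(y(2^{-n}+\exp(-a_1\sqrt{\log y}))\big)
\]
for some $a_1>0$.

For fixed $\fu$, the number $b_c(\fu\fm')$ is the Fourier coefficient at $(s_i)$ of the bounded function $J\mapsto c(J)\chi_J(\fu)$ on $(\ZZ/2)^n$. By Parseval's identity, the same bound therefore holds for $\sum_{\N\fm'\le y}|b_c(\fu\fm')|^2$. We insert this in \eqref{eq:theta} and separate the $\fu$ of norm at most $y^{1/2}$ from the others. This gives
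\[
\sum_{y<\N\fm\le2y}|b_c(\fm)|^2\theta(\fm)\ll2^{-n}+\exp\big(-\tfrac{a_1}2\sqrt{\log y}\big)+y^{-1/8}.
\]
Summing over dyadic intervals proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:analytic}]
\emph{Step 1: the approximate functional equation.}
Let $\pi\in\cC(n)$ and $J\subset\{1,\dots,n\}$. The root number of $\pi\otimes\chi_J$ is that of $\pi$, which we denote by $\varepsilon_\pi$. Indeed, $\chi_J$ is trivial at $\fn\infty$, while at each $\fl_j$ the character $\omega$ is trivial and $-1$ is a square. Let $L^*(s)$ be the product of $L(1/2+s,\pi\otimes\chi_J)$, its archimedean factor and the $s/2$-th power of its conductor. Then $L^*(s)=\varepsilon_\pi\overline{L^*(-\bar s)}$. Put $Q(s)=\prod_{\fp\mid\fn}L(1/2+s,\pi_\fp)^{-1}$ and
\[
I_J=\frac1{2\pi i}\int_{(2)}L^*(s)\,Q(s)\overline{Q(-\bar s)}\,e^{s^2}\frac{ds}s.
\]
Shifting the contour gives $|Q(0)|^2L^*(0)=I_J+\varepsilon_\pi\overline{I_J}$. Up to a non-zero factor independent of $J$, the integral $I_J$ is equal to
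\[
S_J=\sum_\fm\frac{\xi(\fm)\chi_J(\fm)\lambda(\fm)}{\N\fm^{1/2}}\Psi_\pi\Big(\frac{\N\fm}{\N\fc_J}\Big),\qquad\Psi_\pi(y)=\frac1{2\pi i}\int_{(2)}H_\pi(s)y^{-s}\frac{ds}s.
\]
Here $H_\pi$ is independent of $J$ and $H_\pi(0)=1$. For large $n$, it is holomorphic in $|\mathrm{Re}\,s|\le100$, where it satisfies $H_\pi(s)\ll R^{\mathrm{Re}\,s}e^{-|\mathrm{Im}\,s|}$. This follows from Stirling's formula and the temperedness of $\pi$ (see \cite{Bl}). Consequently
\[
\Psi_\pi(y)=1+O\big((y/R)^{100}\big),\qquad\Psi_\pi(y)=O\big((R/y)^{100}\big).
\]
Set $S_c=2^{-n}\sum_Jc(J)S_J$. For $J\in\cJ_n$ we have $I_J=-\varepsilon_\pi\overline{I_J}$, so all these $S_J$ lie on a single real line through the origin. If $c_+$ and $c_-$ are real and supported on $\cJ_n$, we thus have
\begin{equation}\label{eq:line}
\mathrm{Im}\big(S_{c_+}\overline{S_{c_-}}\big)=0\qquad\text{on }\cC(n).
\end{equation}

\emph{Step 2: truncation.}
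Let $c=O(1)$, and let $b_{c,X}$ be the restriction of $b_c$ to $\N\fm\le X$. We claim that, for fixed $X$ and $n\to\infty$,
\begin{equation}\label{eq:trunc}
\EE_n\big(1_{\cC(n)}\,|S_c-S[b_{c,X}]|^2\big)\ll\exp(-a\sqrt{\log X})+o(1).
\end{equation}
Since $\N\fc_J=\exp(O(n^2))=R^{o(1)}$, the terms with $\N\fm>R^{11/10}$ are negligible. In the range $\N\fm\le R^{1/2}$, we replace $\Psi_\pi$ by $1$ and apply Lemma~\ref{lem:trace}(c), \eqref{eq:Schur} and Lemma~\ref{lem:tail}.

In the remaining range, we move the integral defining $\Psi_\pi$ to $\mathrm{Re}\,s=1/\log R$. The contribution to $S_c$ is then
\[
\ll\log R\int|S[b^{(s)}]|\,e^{-|\mathrm{Im}\,s|}\,|ds|.
\]
Here $b^{(s)}$ is the restriction to that range of the function attached to $J\mapsto c(J)\N\fc_J^s=O(1)$, and it does not depend on $\pi$. By the same three estimates, the mean square of this contribution is
\[
\ll(\log R)^2\Big(\exp\big(-a\sqrt{(\log R)/2}\big)+2^{-n}\log R+R^{-1/2}\Big).
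\]
This tends to zero because $\log R=rn^3$, and \eqref{eq:trunc} follows.

\emph{Step 3: the limit.}
Suppose that $\#\cJ_n\gg2^n$ along a subsequence. Let $\Omega$ be the compact space of completely multiplicative functions on ideals with values in $\{0,\pm1\}$ that do not vanish at primes other than the $\fl_j$. After passing to a further subsequence, the measures on $\Omega$ giving mass $2^{-n}$ to each $\chi_J$ with $J\in\cJ_n$ converge weakly to a measure $\nu\ne0$.

For an open and closed subset $\Omega'\subset\Omega$, put $b_{\Omega'}(\fm)=\int_{\Omega'}\chi(\fm)\,d\nu(\chi)$. This is the pointwise limit of $b_c$, where $c$ is the indicator function of $\{J\in\cJ_n:\chi_J\in\Omega'\}$. By Lemma~\ref{lem:tail},
\begin{equation}\label{eq:l2}
\sum_\fm|b_{\Omega'}(\fm)|^2\theta(\fm)<\infty.
\end{equation}
By \eqref{eq:Schur}, the series $S[b_{\Omega'}]$ converges unconditionally in $L^2(\PP)$.

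We show that $S[b_{\Omega'}]\ne0$ almost surely if $\nu(\Omega')>0$. For $s\in\{0,\pm1\}$ and $q=\N\fp$, put
\[
L_\fp(s)=\big(1-s\xi(\fp)\lambda(\fp)q^{-1/2}+s^2\omega(\fp)q^{-1}\big)^{-1}.
\]
Let $\mathcal S$ be a finite set of primes. Split $\Omega'$ according to the values $s_\fp=\chi(\fp)$ for $\fp\in\mathcal S$. This expresses $S[b_{\Omega'}]$ as a finite sum of products $\prod_{\fp\in\mathcal S}L_\fp(s_\fp)$, with coefficients that depend only on the coordinates outside $\mathcal S$. As a function of the coordinates in $\mathcal S$, it is real analytic, so it vanishes either identically or on a null set. Up to a null set, the event $S[b_{\Omega'}]=0$ therefore does not depend on these coordinates. By Kolmogorov's zero-one law, it has probability $0$ or $1$. Since $\omega(\fl_j)=1$ for all $j$, we have
\[
\EE S[b_{\Omega'}]=\prod_{\fp\nmid\fn}\big(1-\omega(\fp)\N\fp^{-2}\big)^{-1}\int_{\Omega'}\prod_{\chi(\fp)=0}\big(1-\N\fp^{-2}\big)\,d\nu(\chi)\ne0.
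\]
The probability is thus $0$.

\emph{Step 4: the contradiction.}
Since $\omega\ne1$, the sum of $1/\N\fp$ over the primes with $\omega(\fp)\ne1$ diverges. By \eqref{eq:l2}, one of these primes satisfies $|b_\Omega(\fp)|<\nu(\Omega)$. It is none of the $\fl_j$, so both sets $\Omega_\pm=\{\chi:\chi(\fp)=\pm1\}$ have positive measure. Put $S_\pm=S[b_{\Omega_\pm}]$. Then $S_\pm=L_\fp(\pm1)S'_\pm$, where the $S'_\pm$ are almost surely non-zero and do not depend on $\lambda(\fp)$. We have
\[
\frac{L_\fp(1)}{L_\fp(-1)}=\frac{z+\lambda(\fp)}{z-\lambda(\fp)},\qquad z=q^{1/2}\xi(\fp)^{-1}+q^{-1/2}\xi(\fp).
\]
The number $z$ is not real, because $\xi(\fp)^2\ne1$. This ratio therefore maps the real line injectively into a circle, and a circle meets a line in at most two points. It follows that
\begin{equation}\label{eq:notline}
\mathrm{Im}\big(S_+\overline{S_-}\big)\neq0\qquad\text{almost surely}.
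\end{equation}

Let $c_\pm$ be the indicator function of $\{J\in\cJ_n:\chi_J\in\Omega_\pm\}$. Let $\Phi\ge0$ be a bounded Lipschitz function on $\CC^2$. We use \eqref{eq:trunc} and Lemma~\ref{lem:trace}(b), letting first $n$ and then $X$ tend to infinity. This yields
\[
\limsup_n\EE_n\big(1_{\cC(n)}\Phi(S_{c_+},S_{c_-})\big)\le\EE\,\Phi(S_+,S_-).
\]
Let $\Phi$ decrease to the indicator function of the closed set $\{\mathrm{Im}(z_1\bar z_2)=0\}$. By \eqref{eq:line} and Lemma~\ref{lem:trace}(a), the left-hand side stays above a positive constant. By \eqref{eq:notline}, the right-hand side tends to zero. This contradiction proves Proposition~\ref{pro:analytic}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Examples}\label{S:ex}

We illustrate the two extreme choices of $\Sigma$ for $F=\QQ(\sqrt5)$. The proof does not give numerical values for the implied constants.

\subsection*{Weight $(k,2)$}
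Let $\omega$ be the quadratic character of $F(\sqrt{13})/F$ and let $\fn=(13)$. The number of forms in $\cF_{(k,2)}$ grows linearly with the even integer $k$. By Theorem~\ref{thm:main}, the number of them with $L(1/2,\pi)=0$ is bounded independently of $k$. By Shimura's algebraicity theorem \cite{Sh}, these exceptions are permuted by $\mathrm{Aut}(\CC/F)$. Their Hecke fields therefore have bounded degree. In other words, there is a constant $c$ such that $L(1/2,\pi)\neq0$ for every $\pi\in\bigcup_k\cF_{(k,2)}$ whose Hecke field has degree greater than $c$.

\subsection*{Weight $(k,k)$}
Let $\omega=1$ and let $\fn$ be arbitrary. Let $F'=F(\cos(2\pi/7))$, and let $\psi$ be a cubic character of $F'/F$. The base change of $\pi$ to $F'$ satisfies
\[
L(s,\pi_{F'})=L(s,\pi)L(s,\pi\otimes\psi)L(s,\pi\otimes\psi^2).
\]
The size of $\cF_{(k,k)}$ has the order of $k^2$. By Corollary~\ref{cor:twist}, all but $O(k)$ of its elements satisfy
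\[
\mathrm{ord}_{s=1/2}L(s,\pi_{F'})=\mathrm{ord}_{s=1/2}L(s,\pi).
\]
The same holds for any abelian extension $F'/F$ of odd degree.

\end{document}
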